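\documentclass[11pt]{article}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}

\title{Proof of the scaling relation for three-dimensional\\
terminally attached self-avoiding walks and bridges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the exponents of self-avoiding walks, terminally attached
walks and bridges on the simple cubic lattice satisfy
$2\gamma_1=\gamma+\gamma_b$ whenever they exist. This relation, for which
Clisby, Conway and Guttmann gave numerical evidence, follows from an
unconditional estimate for the three generating functions that holds on
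$\Z^d$ for every $d\ge2$. We also express the associated amplitude ratio
in terms of the probability that a walk crosses some horizontal plane
exactly once.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A self-avoiding walk (SAW) on $\Z^d$ is a nearest-neighbour path whose
vertices are all different. Let $c_n$ count the $n$-step SAWs from the
origin. The \emph{growth constant} $\mu=\lim c_n^{1/n}$
exists~\cite{HM54}, and we write $x_c=1/\mu$. Our chief interest is in
the simple cubic lattice, $d=3$, but everything below applies to any
$d\ge2$.

Call the last coordinate $z$ the height, and let $z^{(i)}$ be the height
of the $i$th vertex of an $n$-step SAW from the origin. The walk is a
\emph{terminally attached walk} (TAW) if $z^{(i)}\ge0$ for all $i$. It is
a \emph{bridge} if $0<z^{(i)}\le z^{(n)}$ for $0<i\le n$, and an
\emph{arch} if it is a TAW with $z^{(n)}=0$. These three classes are
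counted by $t_n$, $b_n$ and $a_n$, and the generating functions are
\begin{align*}
C(x)&=\sum_{n\ge0}c_nx^n, & T(x)&=\sum_{n\ge0}t_nx^n,\\
B(x)&=\sum_{n\ge1}b_nx^n, & A(x)&=\sum_{n\ge0}a_nx^n.
\end{align*}
It is believed that, for positive amplitudes $A_c$, $A_t$ and $A_b$,
\begin{align}
c_n\sim A_c\,\mu^n n^{\gamma-1},\qquad
t_n\sim A_t\,\mu^n n^{\gamma_1-1},\qquad
b_n\sim A_b\,\mu^n n^{\gamma_b-1},
\label{eq:strong}
\end{align}
and that arches behave in the same way with an exponent $\gamma_{11}$. By
the \emph{existence} of the exponents we mean only the weaker statements
\begin{align}
c_n=\mu^n n^{\gamma-1+o(1)},\quad
t_n=\mu^n n^{\gamma_1-1+o(1)},\quad
b_n=\mu^n n^{\gamma_b-1+o(1)},
\label{eq:weak}
\end{align}
and likewise for $a_n$.

Scaling theory predicts two relations among these exponents and the size
exponent $\nu$. The first, $2\gamma_1-\gamma_{11}=\gamma+\nu$, goes back
to Barber~\cite{B73}. The second, $\gamma_b=\gamma_{11}+\nu$, was derived
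by Duplantier and Guttmann~\cite{DG19,DG20} from the non-rigorous theory
of polymer networks. Together they give
\begin{align}
2\gamma_1=\gamma+\gamma_b.
\label{eq:scaling}
\end{align}
Clisby, Conway and Guttmann~\cite{CCG16} assumed (\ref{eq:strong}) and
tested (\ref{eq:scaling}) on the simple cubic lattice. Their Monte Carlo
estimates were $\gamma_1=0.677667(17)$, $\gamma_b=0.198352(27)$ and
$2\gamma_1-\gamma_b-\gamma=0.000025(30)$, with $\gamma=1.156957(9)$.

Rigorous comparisons of the three classes begin with the unfolding
argument of Hammersley and Welsh~\cite{HW62}, and with Kesten's renewal
theory for bridges~\cite{K63}, which Lawler, Schramm and
Werner~\cite{LSW04} applied to half-space walks. The inequality
$2\gamma_1\le\gamma+\gamma_b$ is an easy consequence of the renewal
structure, as we shall see. The difficulty lies in the opposite
inequality, which calls for a sharp bound on the weight of a \emph{fold},
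that is, two mutually avoiding bridges joined at one end.

The closest earlier work is that of Lu~\cite{L26}. In improving the
Hammersley--Welsh bound for the square lattice, Lu showed that folds of
height at most $h$ obey the same bound as single bridges, up to a factor
$\exp O(\sqrt{\log h})$. That proof depends on the Jordan curve theorem.
We know of no earlier estimate of this kind, and no proof of
(\ref{eq:scaling}), in three dimensions.

In this paper we prove the following result, which involves no unproved
hypothesis.

\begin{theorem}
Let $d\ge2$, and put
$\Phi(x)=\exp\big(7\sqrt{\log C(x)\,\log\log C(x)}\big)$. For all $x<x_c$
sufficiently close to $x_c$,
\begin{align}
\frac1{\Phi(x)}\le\frac{2x\,T(x)^2}{C(x)\,(1+B(x))}\le1
\qquad\text{and}\qquad A(x)\le\Phi(x).
\label{eq:main}
\end{align}
\end{theorem}

Since $\Phi=C^{o(1)}$, the theorem gives a form of the scaling relation
that does not mention exponents,
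\begin{align}
\lim_{x\uparrow x_c}\frac{2\log T(x)-\log B(x)}{\log C(x)}=1.
\label{eq:logform}
\end{align}

\begin{corollary}
If the exponents in (\ref{eq:weak}) exist, then
$2\gamma_1=\gamma+\gamma_b$. If $\gamma$ and $\gamma_{11}$ exist, then
$\gamma_{11}\le0$.
\end{corollary}

\subsection{Universal amplitude ratio}

Under (\ref{eq:strong}), the corollary shows that the limit
\begin{align}
K=\lim_{n\to\infty}\frac{t_n^2}{c_n\,b_{n+1}}=\frac{A_t^2}{\mu A_cA_b}
\label{eq:K}
\end{align}
exists and is positive and finite. This ratio was introduced
in~\cite{CCG16}, where it was conjectured to be universal and estimated
as $K=0.614730(30)$ for $d=3$.

The ratio has a geometric meaning. Call a vertical step of a SAW a
\emph{cut step} if no other step of the walk joins the same two layers,
and let $p_n$ be the fraction of $n$-step SAWs that have a cut step. We
show that if (\ref{eq:strong}) holds with $\gamma_b>0$, then
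\begin{align}
p:=\liminf_{n\to\infty}p_n
=\lim_{x\uparrow x_c}\frac{\sum_np_nc_nx^n}{C(x)}
=\frac{2\,\Gamma(\gamma_1)^2}{\Gamma(\gamma)\,\Gamma(\gamma_b)}\,K.
\label{eq:pK}
\end{align}
In that case a positive fraction of all long SAWs have a cut step. If the
exponents are universal, then $K$ is universal exactly when this
probability is.

\subsection{Assumptions and conventions}

The proof of the theorem uses two classical facts about SAWs. One is the
pair of bounds $b_n\le\mu^n\le c_n$. The other is Kesten's
relation~\cite{K63}, \cite[Eq.~(4.2.4)]{MS93},
\begin{align}
I(x_c)=1.
\label{eq:kesten}
\end{align}
Here $I(x)$ is the generating function of \emph{irreducible} bridges, the
non-empty bridges that are not concatenations of two non-empty bridges.
Every bridge factorises uniquely into irreducible ones, so $1+B=1/(1-I)$.

For $x<x_c$ we write
\begin{align*}
\lambda=\frac{x}{x_c},\qquad N=\frac1{1-\lambda},\qquad
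\ell=\log N,\qquad L=1+B(x)=\frac1{1-I(x)}.
\end{align*}
The bounds on $b_n$ and $c_n$ give $1\le L\le N\le C(x)$. Throughout, $x$
is so close to $x_c$ that $\ell$ exceeds a large constant depending only
on $d$. We use this freely to absorb constants into powers of $\ell$.

\subsection{Outline}

In Sec.~\ref{sec:decomp} we reduce the theorem to an upper bound on
$kq_k$, where $q_k$ is the probability that two random bridges with $k$
factors each avoid one another. In Sec.~\ref{sec:single} we show that a
smaller walk can be attached to the shorter arm of a fold without meeting
the longer arm. This is the step that takes the place of planarity. In
Sec.~\ref{sec:nested} we use it to nest folds inside one another, each
contributing a factor of order $kq_k$ to the weight. If $kq_k$ were
large, there would be more such walks than $C(x)$ allows, and this
completes the proof in Sec.~\ref{sec:analysis}. We conclude in
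Sec.~\ref{sec:discussion}.

The nested walks are of the type that appears in the Hammersley--Welsh
decomposition~\cite{HW62}. Repeating a fold in order to amplify an excess
of weight is also the plan of Lu's planar argument~\cite{L26}.

\section{Decomposition of walks}
\label{sec:decomp}

A \emph{path} is a finite, possibly empty, sequence of nearest-neighbour
steps from the origin. It need not be self-avoiding. A path $\omega$ has
$|\omega|$ steps, end-point $v(\omega)$ and final height $h(\omega)$. We
write $\omega\circ\omega'$ for concatenation, $\bar\omega$ for $\omega$
traversed backwards and moved to start at the origin, and $-\omega$ for
the image of $\omega$ under $y\mapsto-y$. In unions and intersections a
path stands for its set of vertices, and $y+\omega$ is the translate of
that set.

Let $e$ be the upward unit step, and $u$ a fixed horizontal unit step. A
\emph{positive walk} is a SAW whose vertices, apart from the first, have
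positive height. The empty path counts as a positive walk, and as a
bridge with no factors.

\subsection{Cut steps}

A bridge is factorised by splitting it just before each cut step, so its
number of factors equals its number of cut steps. For a non-empty bridge
$Y$ with steps $(e,s_2,\dots,s_n)$, let $Y^*$ have steps
$(e,s_n,\dots,s_2)$. The part of $Y^*$ after the first step is a point
reflection of the corresponding part of $Y$. Hence $Y\mapsto Y^*$ is an
involution on bridges that preserves the length and the number of
factors. Comparing steps, we see that
\begin{align}
e\circ(-\bar Y)=Y^*\circ e.
\label{eq:star}
\end{align}

Let $R(x)=\sum_nR_nx^n\ge1$ be the generating function of TAWs with no
cut step. If $\omega$ is any TAW, we split the positive walk
$e\circ\omega$ just before its last cut step, and obtain
\begin{align}
e\circ\omega=X\circ e\circ\omega',
\label{eq:split}
\end{align}
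where $X$ is a bridge and $\omega'$ is a TAW with no cut step. Every such
pair $(X,\omega')$ occurs exactly once, so $T=LR$.

The plane crossed by a cut step of a SAW separates the two ends of the
walk, so all the cut steps point the same way. Suppose that they point
up. Splitting at the first one writes the walk uniquely as
$(-\bar\omega_1)\circ e\circ\omega_2$, where $\omega_1$ is an arbitrary
TAW with no cut step and $\omega_2$ is an arbitrary TAW. Therefore
\begin{align}
\sum_np_nc_nx^n=2xRT=\frac{2x\,T^2}{1+B}.
\label{eq:cut}
\end{align}
The ratio in (\ref{eq:main}) is thus the probability $P(x)$ that a SAW,
chosen with weight $x^{|\omega|}$, has a cut step. In particular it is at
most 1.

\subsection{Folds}

By (\ref{eq:kesten}), giving each irreducible bridge $\beta$ the weight
$x_c^{|\beta|}$ defines a probability distribution. Take two independent
sequences of independent samples from it, and let $X_k$ and $Y_k$ be the
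concatenations of their first $k$ terms. Then
$\PP(Y_k=Y)=x_c^{|Y|}$ for each bridge $Y$ with $k$ factors, and
$\E\lambda^{|Y_k|}=I^k$, where $I=I(x)$. Define
\begin{align*}
\cD_k=\{X_k\cap(u+Y_k)=\emptyset\},\qquad q_k=\PP(\cD_k),\qquad
Q=\sum_{k\ge0}q_kI^k.
\end{align*}
The events $\cD_k$ decrease with $k$, and $q_0=1$. We claim that
\begin{align}
\frac1{P(x)}\le\frac1x+4(d-1)Q,\qquad A(x)\le1+\frac{8(d-1)}{x}\,Q.
\label{eq:reduce}
\end{align}

Consider the lowest layer visited by a SAW. A vertex in that layer meets
at most one vertical step. So if the layer contains no step of the walk,
it contains an end-point, and the walk or its reversal is a TAW. Such
walks contribute at most $2T$ to $C$.

Every other SAW has a first step lying in its lowest layer. At the price
of a factor $2(d-1)$ we may take this step to be $u$. The walk is then
$\bar\omega_1\circ u\circ\omega_2$, with TAWs $\omega_1$ and $\omega_2$
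such that $e\circ\omega_1$ and $u+(e\circ\omega_2)$ are disjoint. Apply
(\ref{eq:split}) to both. The two final parts contribute at most $R^2$.
The two bridges, with $k$ and $l$ factors say, are disjoint. If $l\le k$,
we keep this constraint only for the first $j=\lfloor l/2\rfloor$ factors
of each, and use $x\le x_c$ for those factors. The bridges then have
weight at most $q_jI^{k+l-2j}\le q_jI^k$. The case $k\le l$ is the same,
and so
\begin{align*}
C\le2T+4(d-1)xR^2\sum_{l\ge0}\sum_{k\ge l}q_{\lfloor l/2\rfloor}I^k
\le2T+8(d-1)xR^2LQ.
\end{align*}
Dividing by $2xRT=2xR^2L$ gives the first bound in (\ref{eq:reduce}).

A non-empty arch $\omega$ has a step in its highest layer. Split
$-\omega$ as above. Now $e\circ\omega_1$ and $e\circ\omega_2$ are
themselves bridges, of equal height and of total length $|\omega|+1$. For
each $l$, at most one $k$ satisfies $h(X_k)=h(Y_l)$. Treating $l\le k$
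and $k\le l$ alike, we find
\begin{align*}
x(A-1)\le4(d-1)\sum_{l\ge1}\E\big[\lambda^{|Y_l|};\cD_{\lfloor l/2\rfloor}\big]
\le4(d-1)\sum_{l\ge1}q_{\lfloor l/2\rfloor}I^{\lceil l/2\rceil}.
\end{align*}
The last sum is at most $2Q$, which gives the second bound.

For real $a\ge1$, let
\begin{align*}
F(a)=\max_{1\le j\le a}jq_j.
\end{align*}
Clearly $F(a)\le a$. If $1\le b<j\le a$, then
$jq_j\le aq_{\lfloor b\rfloor}\le aF(b)/\lfloor b\rfloor$, and hence
\begin{align}
F(a)\le\frac{2a}{b}\,F(b)\qquad(1\le b\le a).
\label{eq:F}
\end{align}
Splitting the sum for $Q$ at $L$ gives
\begin{align}
Q\le1+F(L)\sum_{1\le j\le L}\frac1j+Lq_{\lfloor L\rfloor}
\le1+(3+\ell)F(L).
\label{eq:QF}
\end{align}
It remains to bound $F(L)$.

\section{Analysis of a single fold}
\label{sec:single}

Call an integer $k$ a \emph{good scale} if
\begin{align*}
1\le k\le L/\ell^5\qquad\text{and}\qquad kq_k=F(k)\ge1.
\end{align*}
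In this section and the next, $k$ is a good scale. We put
$j_0=\lceil k/2\rceil$ and $J=\{j_0,\dots,k\}$. Then $k/2\le|J|\le k$,
and since $jq_j\le kq_k$,
\begin{align}
q_j\le2q_k\qquad(j\in J).
\label{eq:double}
\end{align}

\subsection{Cost of a path}

We need to say when a walk is small compared with a bridge of $k$
factors, without knowing anything about the shape of either. A
\emph{cost} is a function $\rho$ from paths to $[0,\infty)$ such that
\begin{gather}
\rho(\omega\circ\omega')\le\rho(\omega)+\rho(\omega'),\qquad
\rho(\bar\omega)=\rho(-\omega)=\rho(\omega),
\label{eq:cost1}\\
\rho(e)\le1,\qquad\rho(u)\le1,\qquad
\E\rho(Y_m)^2\le m\quad\text{for all }m\ge0.
\label{eq:cost2}
\end{gather}
The definition does not involve $k$. One example is
\begin{align}
\rho_0(\omega)=\sqrt{L\,(1-\lambda^{|\omega|})}.
\label{eq:rho0}
\end{align}
Indeed, $1-\lambda^n$ is subadditive in $n$, a single step has
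$\rho_0^2=L/N\le1$, and $\E\rho_0(Y_m)^2=L(1-I^m)\le m$.

Although $\cD_j$ may be very unlikely, conditioning on it raises a cost
only slightly. For every cost $\rho$, every $j\in J$ and $1\le m\le k$,
\begin{align}
\E\big[\rho(Y_m)^2;\cD_j\big]\le8\ell^2kq_k,\qquad
\E\big[\rho(X_m)^2;\cD_j\big]\le8\ell^2kq_k.
\label{eq:dyadic}
\end{align}
To see this, let $Y^{(i)}$, for $0\le i\le\log_2m$, be the part of $Y_m$
made of the factors with indices in $[2^i,2^{i+1})$. It has at most $2^i$
factors. It is independent of the event $\cD_{\lfloor2^{i-1}\rfloor}$,
which contains $\cD_j$ because $2^{i-1}\le k/2\le j$. Thus
\begin{align*}
\E\big[\rho(Y^{(i)})^2;\cD_j\big]\le2^iq_{\lfloor2^{i-1}\rfloor}\le2kq_k,
\end{align*}
where we use $kq_k\ge1$ if $i=0$ and $kq_k=F(k)$ otherwise. There are at
most $1+\log_2N\le2\ell$ parts, and $\rho(Y_m)\le\sum_i\rho(Y^{(i)})$.
Minkowski's inequality gives (\ref{eq:dyadic}) for $Y_m$. The proof for
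$X_m$ is identical.

\subsection{Extension of the shorter arm}

Regard the arm $X_k$, together with everything above its top layer, as an
obstacle
\begin{align*}
\Xi=\Xi(X_k)=X_k\cup\{y\in\Z^d:z(y)>h(X_k)\}.
\end{align*}
The central estimate of this paper is the following. \emph{For each good
scale $k$ there is a cost $\rho_k$ such that, for every path $\omega$,}
\begin{align}
\sum_{j\in J}\PP\big((u+(Y_j\circ\omega))\cap\Xi=\emptyset\big)
\ge q_k\Big(\frac{k}{32}-192\,d\mu^2\ell\,\rho_k(\omega)^2\Big).
\label{eq:extend}
\end{align}
The reason is that, given the obstacle, the distribution of the end of
the second arm changes very little under small translations. We show this
by bounding a Hellinger distance by an entropy increment. That idea comes
from the entropy method for random walks, as developed by Kaimanovich and
Vershik~\cite{KV83} and, quantitatively, by Benjamini, Duminil-Copin,
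Kozma and Yadin~\cite{BDKY15}. The version needed here is derived in
full.

\paragraph{Density of the end-point.}
For $j\ge0$ let $\cG_j$ be the event that $u+Y_j$ avoids $\Xi$. These
events decrease, $\cG_j\subseteq\cD_j$ for $j\le k$, and
$\cG_k=\cD_k\cap\{h(Y_k)\le h(X_k)\}$. Let $\sigma$ be the coordinate
reflection that reverses $u$. The map
$(X_k,Y_k)\mapsto(\sigma Y_k,\sigma X_k)$ preserves both the distribution
and the event $\cD_k$, and it exchanges the two heights. With
(\ref{eq:double}) this gives
\begin{align}
\PP(\cG_j)\ge q_k/2\quad(j\le k),\qquad
\PP(\cG_j)\le2q_k\quad(j\ge j_0).
\label{eq:G}
\end{align}
For $y\in\Z^d$ define the following functions, which depend on $X_k$:
\begin{align*}
g_j(y)=\PP\big(\cG_j,\ u+v(Y_j)=y\ \big|\ X_k\big),\qquad
g=\sum_{j\in J}g_j.
\end{align*}
We have $\sum_yg(y)\le k$. Also $g\le1$, since $h(Y_j)$ increases
strictly with $j$.

Let $\chi_\omega(y)$ be 1 if $y+\omega$ avoids $\Xi$, and 0 otherwise.
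Define an operator $U_\omega$ on functions $\phi$ on $\Z^d$ by
\begin{align*}
(U_\omega\phi)(y+v(\omega))=\chi_\omega(y)\,\phi(y).
\end{align*}
It moves mass along $\omega$ and discards whatever meets the obstacle.
Let $Y'$ be a copy of $Y_m$ that is independent of everything else, and
let $\E'$ denote the average over $Y'$ alone. Since the factors are
independent, $\E'U_{Y'}g_j=g_{j+m}$. The sum over $j\in J$ telescopes, so
that pointwise
\begin{align}
g-\E'U_{Y'}g\le s_m:=\sum_{j=j_0}^{j_0+m-1}g_j,
\qquad\text{and}\qquad\E\sum_ys_m(y)\le2mq_k
\label{eq:telescope}
\end{align}
by (\ref{eq:G}).

\paragraph{A truncated square root.}
Put $\varepsilon=(3N)^{-d}/16$ and
\begin{align*}
f=\sqrt{g+\varepsilon}-\sqrt\varepsilon.
\end{align*}
Then $f^2\le g$. Also $f^2\ge(g-\varepsilon)/2$, because
$2\sqrt{\varepsilon(g+\varepsilon)}\le2\varepsilon+(g+\varepsilon)/2$.

Let $\Lambda$ be the set of lattice points in $u+[-N,N]^d$, so that
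$\varepsilon|\Lambda|\le1/16\le kq_k/16$. If $u+v(Y_j)\notin\Lambda$,
then $|Y_j|>N$, and so $\rho_0(Y_j)^2\ge L/2$. For $j\in J$, Markov's
inequality and (\ref{eq:dyadic}) give
\begin{align*}
\PP\big(\cG_j,\ u+v(Y_j)\notin\Lambda\big)\le16\ell^2kq_k/L\le q_k/4.
\end{align*}
By (\ref{eq:G}), it follows that
$\E\sum_{y\in\Lambda}g(y)\ge|J|q_k/4\ge kq_k/8$. Hence
\begin{align}
\E\sum_yf(y)^2\ge\frac12\Big(\frac{kq_k}{8}-\frac{kq_k}{16}\Big)
=\frac{kq_k}{32}.
\label{eq:mass}
\end{align}

\paragraph{The entropy estimate.}
For $a\ge0$ let $\psi(a)=(a+\varepsilon)\log(1+a/\varepsilon)-a$. Then
$\psi(0)=0$ and $\psi'(a)=\log(1+a/\varepsilon)$, so
$0\le\psi'\le2d\ell$ on $[0,1]$. Applying $\log w\ge1-1/w$ with
$w=\sqrt{(a+\varepsilon)/(b+\varepsilon)}$, we get
\begin{align*}
\psi(a)-\psi(b)-\psi'(b)(a-b)
&=(a+\varepsilon)\log\frac{a+\varepsilon}{b+\varepsilon}-(a-b)\\
&\ge\big(\sqrt{a+\varepsilon}-\sqrt{b+\varepsilon}\big)^2.
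\end{align*}
Take $a=U_\omega g(y)$ and $b=g(y)$. The last expression is then
$(U_\omega f(y)-f(y))^2$. As $U_\omega$ only translates values or
replaces them by zero, we have
$\sum_y\psi(U_\omega g)\le\sum_y\psi(g)<\infty$. Summing over $y$
therefore gives
\begin{align*}
\sum_y(U_\omega f-f)^2\le\sum_y\psi'(g)\,(g-U_\omega g).
\end{align*}
Now put $\omega=Y'$, average, and use (\ref{eq:telescope}):
\begin{align}
\E'\sum_y(U_{Y'}f-f)^2\le2d\ell\sum_ys_m.
\label{eq:hellinger}
\end{align}
Since $f^2\le g$, the discarded mass satisfies
\begin{align}
\E'\sum_y(1-\chi_{Y'})f^2\le\sum_y(g-\E'U_{Y'}g)\le\sum_ys_m.
\label{eq:killed}
\end{align}

\paragraph{Construction of the cost.}
For any path $\omega$ let
\begin{align*}
\delta_\omega(y)=
\begin{cases}
|f(y)-f(y+v(\omega))|&\text{if }\chi_\omega(y)=1,\\
f(y)+f(y+v(\omega))&\text{if }\chi_\omega(y)=0,
\end{cases}
\end{align*}
and let $\tau(\omega)=\big(\E\sum_y\delta_\omega(y)^2\big)^{1/2}$, the
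average being over $X_k$. This is a finite, non-random number. It has
three properties.
\begin{itemize}
\item $\tau(\omega\circ\omega')\le\tau(\omega)+\tau(\omega')$. A
concatenation meets $\Xi$ only if one of its parts does. In each case the
triangle inequality gives
$\delta_{\omega\circ\omega'}(y)\le\delta_\omega(y)+\delta_{\omega'}(y+v(\omega))$,
and Minkowski's inequality does the rest.
\item $\tau(\bar\omega)=\tau(\omega)$, because
$\delta_{\bar\omega}(y+v(\omega))=\delta_\omega(y)$.
\item $\tau(\omega)\le\tau(e)+\tau(e\circ\omega)$. The path
$\bar e\circ e\circ\omega$ has the same end-point as $\omega$ and visits
all its vertices, so $\delta_\omega\le\delta_{\bar e\circ e\circ\omega}$.
Now use the first two properties.
\end{itemize}
We can also write
\begin{align*}
\delta_\omega(y)=\big|(U_\omega f-f)(y+v(\omega))\big|+(1-\chi_\omega(y))f(y).
\end{align*}
So (\ref{eq:telescope}), (\ref{eq:hellinger}) and (\ref{eq:killed})
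give, for all $m\ge0$,
\begin{align}
\E\tau(Y_m)^2\le2(2d\ell+1)\cdot2mq_k\le m\eta^2,
\qquad\text{where }\eta^2=12d\ell q_k.
\label{eq:tau}
\end{align}

The bridge $Y_1$ equals $e$ with probability $x_c$, and $e\circ u$ with
probability $x_c^2$. By (\ref{eq:tau}), both $\tau(e)$ and
$\tau(e\circ u)$ are at most $\mu\eta$. The third property then gives
$\tau(u)\le2\mu\eta$. The steps $-e=\bar e$ and $-u=\bar u$ obey the same
bounds as $e$ and $u$. For $m\ge1$, the three properties and
(\ref{eq:star}) give
\begin{align*}
\tau(-Y_m)=\tau(-\bar Y_m)\le\tau(e)+\tau(Y_m^*\circ e)
\le\tau(Y_m^*)+2\mu\eta,
\end{align*}
and $Y_m^*$ has the same distribution as $Y_m$. Define
\begin{align*}
\rho_k(\omega)=\frac{\tau(\omega)+\tau(-\omega)}{4\mu\eta}.
\end{align*}
This function satisfies (\ref{eq:cost1}) and is at most 1 on $e$ and $u$.
It vanishes on the empty path, by (\ref{eq:tau}) with $m=0$. For $m\ge1$,
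\begin{align*}
\big(\E\rho_k(Y_m)^2\big)^{1/2}\le\frac{2\sqrt m+2\mu}{4\mu}\le\sqrt m.
\end{align*}
So $\rho_k$ is a cost.

Finally, the left side of (\ref{eq:extend}) equals
\begin{align*}
\E\sum_yg\,\chi_\omega\ \ge\ \E\sum_yf^2\chi_\omega
\ \ge\ \E\sum_yf^2-\tau(\omega)^2.
\end{align*}
Inserting (\ref{eq:mass}) and $\tau(\omega)\le4\mu\eta\,\rho_k(\omega)$
proves (\ref{eq:extend}).

\section{Generation of nested folds}
\label{sec:nested}

The \emph{head} of a positive walk is the part that ends with its last
visit to its highest layer. The head is a bridge, and we call its number
of factors the \emph{index} of the walk. If $Y$ is a bridge with $j$
factors and $W$ is a positive walk, then $Y\circ W$ is a positive walk
whose index exceeds that of $W$ by $j$.

A \emph{family} is a non-empty set $\cW$ of positive walks, all of the
same index, with finite total weight at $x_c$. Its \emph{weight} and
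\emph{size} are
\begin{align*}
Z(\cW)=\sum_{W\in\cW}x_c^{|W|},\qquad
S(\cW)=\sup_\rho\frac1{Z(\cW)}\sum_{W\in\cW}x_c^{|W|}\rho(W)^2,
\end{align*}
where the supremum is over all costs. We show that a small family can be
placed inside a fold. \emph{If $k$ is a good scale and $\cW$ is a family
with $S(\cW)\le k/\ell^2$, then there is a family $\cW'$ with}
\begin{align}
Z(\cW')\ge\frac{kq_k}{\ell}\,Z(\cW),\qquad S(\cW')\le\ell^3k.
\label{eq:step}
\end{align}

Consider all triples $(X,Y,W)$ in which $X$ is a bridge with $k$ factors,
$Y$ is a bridge with $j$ factors for some $j\in J$, $W\in\cW$, and
$u+(Y\circ W)$ avoids $\Xi(X)$. For each triple form
\begin{align*}
V=\bar X\circ u\circ Y\circ W,\qquad W'=e\circ(-V),
\end{align*}
and let $\cW'$ be the set of the resulting paths $W'$.

The path $V$ descends along $X$, takes the step $u$, and climbs along
$Y\circ W$. The avoidance condition says that it is self-avoiding and
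never rises above its starting point. Its lowest layer contains just the
two ends of the step $u$. So $W'$ is a positive walk, and by
(\ref{eq:star}) its head is
\begin{align*}
e\circ(-\bar X)\circ(-u)=X^*\circ e\circ(-u).
\end{align*}
Every walk in $\cW'$ therefore has index $k+1$.

Different triples give different walks. The head of $W'$ determines $X$,
and the rest of $W'$ determines $Y\circ W$. All members of $\cW$ have the
same index, so the index of $Y\circ W$ determines $j$. Then $Y$ consists
of the first $j$ factors of the head of $Y\circ W$. It follows that
\begin{align*}
Z(\cW')=x_c^2\sum_{W\in\cW}x_c^{|W|}
\sum_{j\in J}\PP\big((u+(Y_j\circ W))\cap\Xi=\emptyset\big),
\end{align*}
which is finite. Since $\rho_k$ is one of the costs in the definition of
$S(\cW)$, the estimate (\ref{eq:extend}) gives
\begin{align}
Z(\cW')\ge x_c^2Z(\cW)\,q_k\Big(\frac k{32}-\frac{192\,d\mu^2k}{\ell}\Big)
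\ge\frac{x_c^2}{64}\,kq_k\,Z(\cW).
\label{eq:Z}
\end{align}
Thus $\cW'$ is a family, and the first part of (\ref{eq:step}) holds.

For the second part let $\rho$ be any cost. We have
$\rho(W')\le2+\rho(X)+\rho(Y)+\rho(W)$, and so
\begin{align*}
\rho(W')^2\le4\big(4+\rho(X)^2+\rho(Y)^2+\rho(W)^2\big).
\end{align*}
Relax the avoidance condition to $\cD_j$, and use (\ref{eq:double}),
(\ref{eq:dyadic}) and $S(\cW)\le k$. This gives
\begin{align*}
\sum_{W'\in\cW'}x_c^{|W'|}\rho(W')^2
&\le4x_c^2Z(\cW)\sum_{j\in J}\Big((4+S(\cW))\,q_j+16\ell^2kq_k\Big)\\
&\le104\,x_c^2Z(\cW)\,\ell^2k^2q_k.
\end{align*}
Dividing by (\ref{eq:Z}), we obtain
$S(\cW')\le6656\,\ell^2k\le\ell^3k$, as required.

\section{Analysis of nested folds}
\label{sec:analysis}

We can now prove the theorem. Let $r$ be the least non-negative integer
such that $F(L)<\ell^{12(r+1)}$. We claim that
\begin{align}
C(x)\ge\ell^{4r^2}.
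\label{eq:many}
\end{align}
This is trivial for $r=0$. Suppose then that $r\ge1$, so that
$F(L)\ge\ell^{12r}$.

Put $k_0=L$. We choose $k_1,\dots,k_r$ in turn so that
$F(k_i)\ge\ell^{12r-6i}$. If this bound holds for some $i<r$, then
$k_i\ge F(k_i)\ge\ell^6$. Let $k_{i+1}$ maximise $jq_j$ over
$1\le j\le k_i/\ell^5$. By (\ref{eq:F}),
\begin{align*}
k_{i+1}q_{k_{i+1}}=F(k_{i+1})=F(k_i/\ell^5)
\ge\frac{F(k_i)}{2\ell^5}\ge\ell^{12r-6(i+1)}.
\end{align*}
So $k_1,\dots,k_r$ are good scales, with $k_i\le k_{i-1}/\ell^5$ and
$k_iq_{k_i}\ge\ell^{6r}$.

Let $\cW_{r+1}$ consist of the empty walk. It has weight 1 and size 0.
For $i=r,r-1,\dots,1$, apply (\ref{eq:step}) to $\cW_{i+1}$ at scale
$k_i$, and call the result $\cW_i$. Each application is permitted,
because for $i<r$ we have
$S(\cW_{i+1})\le\ell^3k_{i+1}\le k_i/\ell^2$. At the end,
\begin{align*}
Z(\cW_1)\ge\ell^{(6r-1)r}\ge\ell^{5r^2},\qquad
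S(\cW_1)\le\ell^3k_1\le L/2.
\end{align*}
The cost $\rho_0$ of (\ref{eq:rho0}) lets us pass from $x_c$ back to $x$:
\begin{align*}
C(x)\ge\sum_{W\in\cW_1}x^{|W|}
=\sum_{W\in\cW_1}x_c^{|W|}\Big(1-\frac{\rho_0(W)^2}{L}\Big)
\ge\frac{Z(\cW_1)}2\ge\ell^{4r^2}.
\end{align*}
This proves (\ref{eq:many}).

It follows that $r\le\frac12\sqrt{\log C/\log\ell}$, and hence
\begin{align}
F(L)\le\ell^{12}\exp\big(6\sqrt{\log C\,\log\ell}\big).
\label{eq:fold}
\end{align}
By (\ref{eq:reduce}) and (\ref{eq:QF}), both $1/P(x)$ and $A(x)$ are at
most $\ell^{15}\exp(6\sqrt{\log C\,\log\ell})$. Since $\ell\le\log C$ and
$\ell$ is large, we have $15\log\ell\le\sqrt{\log C\,\log\ell}$ and
$\log\ell\le\log\log C$. So both quantities are at most $\Phi(x)$.
Together with (\ref{eq:cut}), this proves the theorem. \qed

\subsection{Exponents and amplitudes}

By (\ref{eq:kesten}), $B(x)\to\infty$ as $x\uparrow x_c$. Taking
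logarithms in (\ref{eq:main}) therefore gives (\ref{eq:logform}).

Coefficients of the form $\mu^nn^{\alpha-1+o(1)}$ have generating
function $N^{\max(\alpha,0)+o(1)}$. Assume (\ref{eq:weak}). Then
$\gamma\ge1$ because $c_n\ge\mu^n$, and $\gamma_b\ge0$ because
$B(x_c)=\infty$. So (\ref{eq:logform}) reads
$2\max(\gamma_1,0)=\gamma+\gamma_b$. The right side is positive, and
(\ref{eq:scaling}) follows. If $\gamma$ exists, then
$A(x)\le\Phi(x)=N^{o(1)}$, which rules out $\gamma_{11}>0$. This proves
the corollary, and (\ref{eq:K}) is an immediate consequence.

Now assume (\ref{eq:strong}) with $\gamma_b>0$. As $x\uparrow x_c$,
\begin{align*}
C\sim A_c\Gamma(\gamma)N^{\gamma},\qquad
T\sim A_t\Gamma(\gamma_1)N^{\gamma_1},\qquad
L\sim A_b\Gamma(\gamma_b)N^{\gamma_b}.
\end{align*}
By (\ref{eq:scaling}) the powers of $N$ in $P(x)=2xT^2/(CL)$ cancel. This
gives the last equality in (\ref{eq:pK}). Moreover $P(x)$ is an average
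of the $p_n$ in which the weight of each fixed $n$ tends to zero, so
$\liminf p_n\le\lim P(x)$.

For the reverse inequality, note that $R=T/L\sim A_RN^a$, where
\begin{align*}
a=\gamma_1-\gamma_b,\qquad
A_R=\frac{A_t\Gamma(\gamma_1)}{A_b\Gamma(\gamma_b)}.
\end{align*}
Here $a\ge0$ because $R\ge1$, and $a+\gamma_1=\gamma$ by
(\ref{eq:scaling}). Consider the measure on $[0,\infty)$ that puts mass
$n^{-a}R_jx_c^j$ at each point $j/n$. Its Laplace transform at $s>0$ is
$n^{-a}R(x_c\exp(-s/n))$, which tends to $A_Rs^{-a}$. By the continuity
theorem for Laplace transforms~\cite[Sec.~XIII.1]{F71}, these measures
converge vaguely to $A_R\,w^{a-1}dw/\Gamma(a)$. For $a=0$ this is to be
read as a mass $A_R$ at the origin.

By (\ref{eq:cut}), $p_nc_n=2\sum_{j<n}R_jt_{n-1-j}$. Keep the terms with
$j\le\theta n$, where $\theta<1$, insert the asymptotic form of $t_n$,
and let $n\to\infty$ and then $\theta\uparrow1$. We obtain
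\begin{align*}
\liminf_{n\to\infty}p_n
\ge\frac{2x_cA_RA_t}{A_c}\int_0^1(1-w)^{\gamma_1-1}\frac{w^{a-1}dw}{\Gamma(a)}
=\frac{2x_cA_RA_t\,\Gamma(\gamma_1)}{A_c\,\Gamma(\gamma)}.
\end{align*}
The right side is $\lim P(x)$, so (\ref{eq:pK}) is proved.

\subsection{Summary of results}

Table~\ref{tab:summary} lists our results, with the hypothesis that each
one requires.

\begin{table}[!ht]
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{ll}
\hline
Result & Hypothesis\\
\hline
$T^2/B=C^{1+o(1)}$ and $A=C^{o(1)}$ as $x\uparrow x_c$ & none\\
$2\gamma_1=\gamma+\gamma_b$ & $\gamma$, $\gamma_1$, $\gamma_b$ exist\\
$\gamma_{11}\le0$ & $\gamma$, $\gamma_{11}$ exist\\
$K$ exists and $0<K<\infty$ & (\ref{eq:strong})\\
$K=p\,\Gamma(\gamma)\Gamma(\gamma_b)/(2\Gamma(\gamma_1)^2)$, with $0<p\le1$
& (\ref{eq:strong}) and $\gamma_b>0$\\
\hline
\end{tabular}
\caption{Results proved for $\Z^d$, $d\ge2$.}
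\label{tab:summary}
\end{center}
\end{table}

Substituting the estimates of~\cite{CCG16} quoted in Sec.~\ref{sec:intro}
into (\ref{eq:pK}) gives $p\approx0.508$ for the simple cubic lattice. So
about half of all very long three-dimensional SAWs should have a cut
step. This number is no more rigorous than the estimates from which it is
calculated.

\section{Discussion and conclusion}
\label{sec:discussion}

\subsection{Possible improvements and extensions}

We have not proved that the exponents exist. However, (\ref{eq:logform})
shows that if any two of $\log C/\log N$, $\log T/\log N$ and
$\log B/\log N$ have finite limits, then so does the third.

The corollary makes the relations of Barber and of Duplantier and
Guttmann equivalent, but proves neither. An arch is a fold whose arms end
at exactly the same height, and a proof along the present lines would
need a sharp estimate for the probability of that event.

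The bound (\ref{eq:fold}) is expressed in terms of $C(x)$, because our
nested walks end deep inside themselves and cannot be concatenated. This
is enough for the scaling relation. A bound in terms of $N$ alone, like
the planar bound of~\cite{L26}, would seem to require a way of leading
the end of the walk out again.

The universality of $K$ also remains open. Equation (\ref{eq:pK}) offers
a test that needs only unconstrained SAWs, although we expect $p_n$ to
converge slowly, since a constant term in $1+B(x)$ produces a relative
correction of order $N^{-\gamma_b}$.

\subsection{Conclusion}

We have proved an unconditional relation between the generating functions
of SAWs, TAWs and bridges on $\Z^d$. It shows that the scaling relation
$2\gamma_1=\gamma+\gamma_b$, previously supported in three dimensions by
simulation and scaling theory, is exact whenever the exponents exist.
Under the usual asymptotic forms, the associated amplitude ratio is an
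explicit multiple of the probability that a long SAW has a cut step.

\end{document}
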